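\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}\newcommand{\cH}{\mathcal H}\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}\newcommand{\cO}{\mathcal O}
\newcommand{\fS}{\mathfrak S}\newcommand{\fN}{\mathfrak N}
\newcommand{\Gh}{\widehat\Gamma}\newcommand{\re}{\operatorname{Re}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title[Mirror arrangements and cubic threefolds]{Hierarchical hyperbolicity, mirror arrangements, and the moduli space of smooth cubic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

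\begin{abstract}
We show that the moduli space of smooth complex cubic threefolds has hierarchically hyperbolic orbifold fundamental group, as conjectured by Allcock and Wright. More generally, we extend their theorem on orthogonal arrangements in ball quotients to arrangements locally modeled on arbitrary finite complex reflection groups. Compact quotients need no further hypothesis. At cusps we add one, and we show by example that it cannot be omitted.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}
Allcock and Wright \cite{AW} recently found a new source of hierarchically hyperbolic groups (HHGs): delete an orthogonal hyperplane arrangement from a complex ball quotient, and take the orbifold fundamental group. Their leading example is the moduli space of smooth cubic surfaces. The moduli space of smooth cubic threefolds is also an arrangement complement in a ball quotient \cite{ACT,LS}, but its hyperplanes do not all cross at right angles. We prove their conjecture \cite[Conjecture 1.5]{AW} that the conclusion survives.

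\begin{theorem}\label{T:cubic}
The moduli space of smooth complex cubic threefolds has hierarchically hyperbolic orbifold fundamental group.
\end{theorem}

For the general statement, let $\cH$ be a locally finite hyperplane arrangement in the complex $n$-ball $B$, invariant under a lattice $\Gamma\subset PU(n,1)$. Write $\Gh$ for the orbifold fundamental group of $\Gamma\backslash(B-\cH)$. The hyperplanes through a cusp give a periodic affine arrangement in $\C^{n-1}$, the quotient of a horosphere by its vertical translations. This splits as an orthogonal product $E_0\times E_1\times\dots\times E_r$, where $E_0$ has no hyperplanes and the other factors are irreducible and essential. We call $E_1,\dots,E_r$ the \emph{cusp factors}.

\begin{theorem}[Main theorem]\label{T:main}
Assume the following.
\begin{enumerate}
\item[(R)] The hyperplanes through any point of $B$ are the mirrors of a finite unitary reflection group of its tangent space.
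\item[(E)] Each cusp factor of dimension at least $2$ is preserved by a reflection of order at least $3$ in each of its hyperplanes.
\end{enumerate}
Then $\Gh$ is an HHG if and only if
\begin{enumerate}
\item[(D)] $E_0$ is a point at every cusp; equivalently, a $1$-dimensional stratum enters every cusp.
\end{enumerate}
In every case $\Gh$ has a relative HHG structure whose only non-hyperbolic coordinate spaces are quasi-isometric to Heisenberg groups, one for each lifted cusp where \textup{(D)} fails.
\end{theorem}

Orthogonal arrangements are those for which the groups in (R) are abelian. For them (E) is vacuous, so we recover \cite[Theorem 1.2]{AW}. Unlike orthogonality, (R) is automatic for mirrors.

\begin{corollary}\label{C:mirrors}
Let $\Gamma\subset PU(n,1)$ be any lattice, and $\cH$ any $\Gamma$-invariant family of mirrors of complex reflections in $\Gamma$.
\begin{enumerate}
\item If $\Gamma$ is cocompact, then $\Gh$ is an HHG.
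\item If the reflections have order at least $3$, then $\Gh$ is an HHG exactly when \textup{(D)} holds.
\item The group $\Gh$ of Allcock's monstrous proposal \cite{A2} is not an HHG, but is a relative HHG whose only non-hyperbolic coordinate spaces are the Heisenberg groups of the Leech cusps.
\end{enumerate}
\end{corollary}

Part (3) confirms another prediction made in \cite{AW}. Our HHGs have solvable word and conjugacy problems and satisfy the Tits alternative \cite{BHS,HHP,DHS}.

It is natural to hope that (R) and (D) alone suffice. This is false.

\begin{theorem}\label{T:counter}
There is a lattice in $PU(3,1)$, with an invariant family of mirrors of reflections of order $2$ satisfying \textup{(D)}, for which $\Gh$ is not an HHG.
\end{theorem}

\subsection{The proof}
Orthogonality does three jobs in \cite{AW}, and each needs a replacement.

\head{Curvature.} We need the universal branched cover of a finite reflection arrangement to be CAT(0). We deform the Euclidean metric through the flat cone metrics of Couwenberg, Heckman and Looijenga \cite{CHL}. An inequality coming from Hodge theory shows that, in suitable coordinates, this deformation never lengthens a curve in the link. Since the link collapses at the end, its short loops can all be shrunk.

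\head{The hyperbolic spaces.} The local groups are now pure complex braid groups, so they need hierarchies of their own. Pushing the same deformation slightly past the collapse gives CAT($-1$) metrics on the branched covers of their projectivized arrangements. These behave just like the branched cover of $B$, and under (E) so do the branched covers of the cusp factors. We treat all three kinds of space in one induction on dimension.

\head{Angles.} The angular coordinate around a hyperplane must be compatible with the local hierarchies along every deeper stratum. We obtain it from a gluing lemma for quasi-cocycles, which takes the place of swaddling.

\head{Architecture.} Sections \ref{S:back} and \ref{S:crit} collect what we quote. Sections \ref{S:curv} and \ref{S:model} build the CAT($-1$) spaces. Sections \ref{S:index}--\ref{S:proj} define the hierarchy, and Sections \ref{S:active} and \ref{S:final} verify its axioms. The appendices treat cusps where (D) fails and prove Theorem \ref{T:counter}.

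\subsection{Previous work}
The closest result is \cite{AW}. We use its criterion for hierarchical hyperbolicity and follow its idea of stratum and angle domains. Earlier, Belegradek and Hruska \cite{BeH} proved relative hyperbolicity for sparse orthogonal arrangements, and Hagen, Martin and Sisto \cite{HMS} built HHG structures on certain Artin groups from CAT($-1$) complexes. Quasimorphisms were introduced as a source of HHG coordinates in \cite{HRSS}. Our irreducible flats are those of De Concini and Procesi \cite{DP}.

The curvature statement we need was conjectured by Allcock \cite{A1} for Coxeter groups, and more generally by Panov and Petrunin \cite{PP1}, who proved it in rank two. The idea of following a short geodesic through a family of metrics is proposed, for a different family, in \cite{PP2}.

\subsection{Questions and conjectures}
We do not classify the cusps where (E) fails, and we do not treat the moduli of rational elliptic surfaces, which also appears in the conjectures of \cite{AW}. The proof of Theorem \ref{T:counter} suggests the following.

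\begin{conjecture}
Under (R) and (D), $\Gh$ is an HHG if and only if no cusp factor contains a real $2$-plane on which the linear form of every hyperplane has real rank at most one.
\end{conjecture}

\section{Background on geometry}\label{S:back}

\subsection{Comparison geometry}
Our general reference is \cite{BH}. Let $C$ be a closed convex set in a complete CAT($-1$) space, with nearest-point projection $p_C$. We use the following standard facts.
\begin{enumerate}
\item[(G1)] If a geodesic stays at distance at least $\eta>0$ from $C$, its projection has length bounded in terms of $\eta$.
\item[(G2)] The set $p_C([x,y])$ is uniformly Hausdorff close to $[p_Cx,p_Cy]$. If $C'\subset C$ is closed and convex, then $p_{C'}p_C$ is uniformly close to $p_{C'}$.
\item[(G3)] Electrifying (coning off) convex subsets gives a uniformly hyperbolic space, in which the old geodesics are uniform unparametrized quasi-geodesics \cite[Proposition 2.6]{KR}.
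\item[(G4)] Given $m$ and $\eta$, a point of a geodesic $m$-gon that is far enough from all corners is within $\eta$ of another side.
\end{enumerate}

Call a loop \emph{shrinkable} if it is null-homotopic through loops of length less than $2\pi$.

\begin{lemma}[Bowditch \cite{Bo}]\label{L:bow}
Let $L$ be a complete length space whose balls of some fixed radius are CAT(1).
\begin{enumerate}
\item $L$ is CAT(1) if every loop of length less than $2\pi$ is shrinkable.
\item A shrinkable loop can be contracted through loops no longer than itself.
\end{enumerate}
\end{lemma}

We need this without local compactness. For (1), see the globalization theorem in \cite{AKP}. For (2), local geodesics of length less than $\pi$ deform uniquely with their endpoints \cite{AKP}. So a path $\alpha$ of length less than $\pi$ straightens, without lengthening, to a local geodesic $\alpha^*$ depending continuously on $\alpha$. Replace the loops of the null-homotopy by inscribed polygons, and cut each into paths $\alpha,\beta$ of equal length with the same endpoints. The condition $\alpha^*=\beta^*$ is open and closed along the homotopy, so it always holds. Now straighten both halves of the given loop and retract the doubled path.

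\subsection{Dunkl connections}
Let $W$ be an irreducible finite unitary reflection group on $V$, with mirror complement $V^\circ$. For a mirror $H=\ker\alpha_H$, let $\pi_H$ be orthogonal projection onto $H^\perp$. Let $a$ be $\dim V$ divided by the number of mirrors, so that $a\sum\pi_H=1$. At $z\in V^\circ$ put
\[
u*v=a\sum_H\frac{\alpha_H(u)}{\alpha_H(z)}\,\pi_Hv,\qquad \nabla^\kappa_uv=\partial_uv-\kappa\,u*v .
\]
The product $*$ is commutative with unit $z$.

\begin{theorem}[{\cite[Sections 2 and 3]{CHL}}]\label{T:CHL}
The connection $\nabla^\kappa$ is flat and torsion-free. It has a parallel Hermitian form $h^\kappa$, real-analytic in $\kappa\ge0$, with $h^0$ the given form. This form is positive definite for $\kappa<1$. If $\dim V\ge2$, then $h^1$ is positive semidefinite with kernel $\C z$.
\end{theorem}

The $\pi_H$ generate $\operatorname{End}V$, so the holonomy is irreducible outside a discrete set of $\kappa$. Hence $h^\kappa$ is invariant under all unitary symmetries of the arrangement.

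\begin{theorem}[{\cite[Section 5]{CHL}}]\label{T:para}
Let $W$ be $G(3,3,3)$, $B_3$, $A_3$, $D_4$ or $A_5$. Then $a=1-2/\ell$, with $\ell=4$ for $A_3$ and $\ell=3$ otherwise. The flat metric $h^1$ on $\bP(V^\circ)$ identifies $W\backslash\bP(V)$ with the quotient of a complex Euclidean space by a crystallographic group. That group is generated by reflections of order $\ell$, whose mirrors form the preimage of the discriminant. Off the discriminant this is an isomorphism of orbifolds.
\end{theorem}

\section{Criteria for hierarchical hyperbolicity}\label{S:crit}

Let $G$ act geometrically on a connected locally finite graph, with vertex set $Z$. A \emph{hierarchy} on $Z$ consists of a $G$-set $\fS$ of domains with invariant relations $\sqsubseteq$ and $\perp$, together with equivariant families of uniformly hyperbolic spaces $\cC U$, uniformly coarsely Lipschitz maps $\pi_U:Z\to\cC U$, and active regions $\cA_U\subset Z$. Write $d_U$ for distance after applying $\pi_U$. Write $U\pitchfork V$ if $U,V$ are neither nested nor orthogonal. We require the following, for some constant $K$.
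\begin{enumerate}
\item[(H0)] \emph{Index set.} Nesting is a partial order with a greatest element and bounded chains. Orthogonality is symmetric, irreflexive, and inherited by nested domains. There are finitely many orbits of orthogonal sets. If $V\sqsubseteq V'$, there is an orthogonal set of proper subdomains of $V'$ such that each domain nested in $V'$ and orthogonal to $V$ is nested in one of them.
\item[(H1)] \emph{Density.} For an orthogonal set $\{U_j\}$, the image of $\bigcap\cA_{U_j}$ is $K$-dense in $\prod\cC U_j$.
\item[(H2)] \emph{Bounded projections.} If $U\pitchfork V$ or $U\sqsubsetneq V$, then $\operatorname{diam}\pi_V(\cA_U)\le K$. In the nested case $\cA_U$ meets $\cA_V$.
\item[(H3)] \emph{Structured redundancy.} If $U\pitchfork V$, every $x$ has $d_U(x,\cA_V)\le K$ or $d_V(x,\cA_U)\le K$. If $U\sqsubsetneq V$ and $d_U(x,x')>K$, then geodesics from $\pi_Vx$ to $\pi_Vx'$ pass within $K$ of $\pi_V(\cA_U)$.
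\item[(H4)] \emph{Enough projections.} The distance $d(x,x')$ is bounded in terms of $\sup_Ud_U(x,x')$.
\item[(H5)] \emph{Progress localization.} Given $P$, there is $N$ such that whenever $d_V(x,x')\le P$, there are at most $N$ domains $U_j\sqsubsetneq V$ with this property: each $T\sqsubsetneq V$ with $d_T(x,x')>N$ is nested in or orthogonal to some $U_j$.
\end{enumerate}

\begin{proposition}[{\cite[Propositions 3.6, 3.7 and Appendix C]{AW}}]\label{P:crit}
If $Z$ has a hierarchy, then $G$ is an HHG. If hyperbolicity of $\cC U$ is waived for nest-minimal $U$, then $G$ is a relative HHG.
\end{proposition}

\section{Branched covers and curvature}\label{S:curv}

Write $\nabla=\nabla^\kappa$, $h=h^\kappa$, $F=h(z,z)$ and $\Delta=\prod\alpha_H$. We have $\nabla z=(1-\kappa)\mathrm{id}$, and $h$ at $tz$ is $|t|^{-2\kappa}$ times $h$ at $z$. For a constant vector $v$,
\begin{equation}\label{E:F}
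\begin{gathered}
\partial_vF=(1-\kappa)h(v,z),\qquad\partial_v\bar\partial_vF=(1-\kappa)^2h(v,v),\\
\partial_v^2F=-\kappa(1-\kappa)h(v*v,z).
\end{gathered}
\end{equation}
For $\kappa<1$, the space $(V^\circ,h)$ is a flat cone with radius function $\sqrt F/(1-\kappa)$. Let $X^\kappa$ be the metric completion of its universal cover, and $L^\kappa$ the link of $X^\kappa$. Define $\Sigma$ by $\dot h=h(\Sigma\,\cdot,\cdot)$, where the dot means $\partial/\partial\kappa$.

\subsection{Local models}
For $p\ne0$, decompose $V=V_0\oplus V_1\oplus\dots\oplus V_k$ under the stabilizer $W_p$, with $V_0$ fixed and the other summands irreducible. The operator $R=a\sum_{H\ni p}\pi_H$ acts on $V_i$, $i\ge1$, as a scalar $a_i>0$. Irreducibility of $W$ gives $a_i<1$.

\begin{lemma}\label{L:chart}
While all $\kappa a_i<1$, there are $W_p$-equivariant holomorphic coordinates $\zeta=(\zeta_i)$ at $p$, tangent to $z-p$ and analytic in $\kappa$, with the following properties. The connection $\nabla$ is the product of the trivial connection on $V_0$ and the Dunkl connections on the $V_i$ with parameters $\kappa a_i$. Moreover
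\begin{equation}\label{E:prod}
h=h_0\oplus c_1h_1\oplus\dots\oplus c_kh_k,
\end{equation}
where $h_0$ and the $c_i$ depend only on $\kappa$, and $h_i$ is the form $h^{\kappa a_i}$ of $V_i$.
\end{lemma}

\begin{proof}
Such decompositions appear in \cite{CHL}; we give a proof to track $\kappa$. Write $\nabla=\nabla'+A$, where $\nabla'$ is the product connection and $A$ is holomorphic at $p$. On homogeneous forms of degree $m\ge1$, the covariant Lie derivative along $z-p$ is $m-\kappa R$ for vector values and $m-\kappa\operatorname{ad}R$ for endomorphism values. Both are invertible. So the radial part of the equation $\nabla'P=PA$ has a unique holomorphic solution with $P(p)=1$. The lowest term of the error $\nabla'P-PA$ is closed, by flatness, and has no radial part. It vanishes by Cartan's formula. Thus $P$ carries $\nabla$ to $\nabla'$.

The endomorphism $J=P^{-1}(1-\kappa R)P$ is parallel, hence closed as a vector-valued $1$-form. Cartan's formula gives a holomorphic vector field $e$ with $\nabla e=J$ and linear part $z-p$. Its flow preserves $\nabla$. Take $\zeta$ to be Poincar\'e's linearizing coordinates for $e$. In them $\nabla$ is dilation invariant, so it equals its leading term $\nabla'$. Each step has a unique solution, which is equivariant and analytic in $\kappa$.

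For generic $\kappa$ the holonomy representations $V_i$ are irreducible, nontrivial and pairwise non-isomorphic. This forces \eqref{E:prod}, which then holds for all $\kappa$ by analyticity.
\end{proof}

Let $\Delta_i$ be the defining polynomial of the arrangement in $V_i$.

\begin{lemma}\label{L:est}
Consider any analytic family of positive definite products \eqref{E:prod}. Let $e,Q,\Theta$ be invariant holomorphic fields of vectors, endomorphisms, and vector-valued bilinear forms. Let $\eta$ be an invariant holomorphic $1$-form plus a combination of the $d\log\Delta_i$ with invariant holomorphic coefficients. Suppose all depend analytically on $\kappa$. Then near $\zeta=0$, locally uniformly in $\kappa$,
\[
|h(\Theta(u,v),e)|\le C|u||v|,\quad|\eta(Q^\dagger e)|\le C,\quad|\eta(\Sigma e)|\le C\Bigl(1+\sum\bigl|\log|\Delta_i|\bigr|\Bigr).
\]
Norms and adjoints here are taken with respect to $h$.
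\end{lemma}

\begin{proof}
We induct on the rank of the group. Invariant tensors are combinations, with holomorphic coefficients, of finitely many multihomogeneous ones having each argument in a single summand. So we may assume ours have this form. An invariant tensor with exactly one argument in $V_i$ has degree at least $1$ in $\zeta_i$.

Scale $\zeta_i$ by $t\in(0,1]$, which multiplies $h_i$ by $t^{-2\lambda}$, where $\lambda=\kappa a_i<1$. We check that each quantity is multiplied by a nonnegative power of $t$.

For the first ratio this is clear unless $e$ lies in $V_i$. In that case the exponent is at least $2-2\lambda$ if neither $u$ nor $v$ lies in $V_i$, and at least $1-\lambda$ otherwise.

For the second quantity, the exponent is at least $-1+2\lambda+1$ if $\eta$ involves $V_i$ and $e$ does not. It is at least $2-2\lambda$ in the reverse case, at least $-1+1$ if both do, and nonnegative if neither does.

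The third is similar: $\Sigma$ is block diagonal, and scaling adds a multiple of $\log t$ to its $i$th block.

So it suffices to work where all $|\zeta_i|=1$. Near such a point, Lemma \ref{L:chart} gives a product of smaller rank, and the first two bounds follow by induction. For the third, let $\upsilon$ be the $\kappa$-derivative of the new coordinates. It is an invariant holomorphic vector field, hence tangent to the mirrors, so $Q=\nabla\upsilon$ is holomorphic. The old and new $\Sigma$ differ by $Q+Q^\dagger$. Finally $\eta(Qe)$ is holomorphic, because $Qe$ is also tangent to the mirrors.
\end{proof}

\subsection{The key inequality}
For the rest of this section $\dim V\ge2$.

\begin{proposition}\label{P:key}
For $0\le\kappa<1$ we have $|h(v*v,z)|\le h(v,v)$.
\end{proposition}

\begin{proof}
By continuity we may take $\kappa>0$ and $z,v$ generic. Restrict to the line $z(t)=z+tv$, which meets the mirrors at distinct points $t_j\ne0$. We will show that
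\begin{equation}\label{E:riesz}
F(t)=\int_\C|t-s|^{2-2\kappa}m(s)\,d^2s\quad\text{with }m\ge0\text{ smooth near }0.
\end{equation}
Differentiating then gives $(1-\kappa)|F_{tt}(0)|\le\kappa F_{t\bar t}(0)$, which is the claim by \eqref{E:F}.

Near infinity, $F$ is $|t|^{2-2\kappa}$ times a smooth function of $1/t$. On such densities on $\bP^1$, the operator in \eqref{E:riesz} is inverted, up to a nonzero real constant, by the finite-part integral
\[
\nu(s)=\mathrm{f.p.}\int_\C|t-s|^{2\kappa-6}F(t)\,d^2t .
\]
These are the standard intertwining operators of $SL_2(\C)$ at a non-integer parameter \cite[Chapter III]{GGV}, and the second is pseudodifferential of order $4-2\kappa$. By Lemma \ref{L:chart}, the singularity of $F$ at $t_j$ is a smooth multiple of $|t-t_j|^{2-2\kappa a}$. Since $a<1$, $F$ lies in the Sobolev space $W^{4-2\kappa,r}$ for some $r>1$. So $\nu$ is a locally integrable function, smooth off the $t_j$. As $F>0$, it suffices to show that $\nu$ has constant sign.

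Fix $s\ne t_j$. Give the trivial bundle $V$ over the punctured line the flat Hermitian metric $|t-s|^{2\kappa}h$. Then $\nu(s)$ is the finite part of the squared $L^2$ norm of $\omega=(t-s)^{-3}z(t)\,dt$. This form is square integrable away from $s$. Near $s$ it has a single-valued primitive $g$, which in a flat frame is a series in the powers $(t-s)^{\kappa-2+k}$, $k\ge0$. Take a cutoff $\chi$ equal to $1$ near $s$, and put $\beta=\omega-d(\chi g)$. This is a closed $L^2$ form. On $|t-s|>\rho$, the integrals of $\omega\wedge\bar\omega$ and $\beta\wedge\bar\beta$ differ by a boundary term. That term is a series in the $\rho^{2(\kappa-2+k)}$, so its finite part is zero. Hence
\[
\nu(s)=\|\beta^{1,0}\|^2-\|\beta^{0,1}\|^2 .
\]

The right side is a multiple of $\int\beta\wedge\bar\beta$, so it is unchanged when $\beta$ is replaced by its $L^2$ harmonic part. The $(1,0)$ component of that part is a holomorphic $L^2$ form $u(t)\,dt$. Square integrability forces $u$ to be holomorphic at each $t_j$, to have at most a simple pole at $s$, and to be $O(t^{-2})$ at infinity. Thus $u=0$ and $\nu(s)\le0$.
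\end{proof}

\begin{lemma}\label{L:end}
At $\kappa=1$, the function $F/(1-\kappa)$ is a positive constant. For $\kappa<1$ near $1$, and all $z,v$ with $h(v,z)=0$, we have $|h(v*v,z)|\le\frac12h(v,v)$.
\end{lemma}

\begin{proof}
By homogeneity it suffices to work in finitely many charts from Lemma \ref{L:chart}. In one of them the vector field $z$ is
\[
p+(1-\kappa)\Bigl(\zeta_0+\sum\zeta_i/(1-\kappa a_i)\Bigr).
\]
By Theorem \ref{T:CHL}, at $\kappa=1$ the $c_i$ are positive and $h_0$ has kernel $\C p$. So
\[
\vartheta:=\frac{h(\cdot,z)}{1-\kappa}=\vartheta_0+\sum\frac{c_i\,h_i(\cdot,\zeta_i)}{1-\kappa a_i},
\]
where $\vartheta_0$ is a form on $V_0$, analytic across $\kappa=1$. By \eqref{E:F}, the function $\vartheta(z)=F/(1-\kappa)$ is constant at $\kappa=1$. If this constant were zero, $F/(1-\kappa)^2$ would converge to a continuous function on $\bP(V)$ with Levi form $h^1$ off the mirrors. That function would be plurisubharmonic and nonconstant, which is impossible.

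Let $\|\cdot\|$ be the norm obtained by replacing $h_0$ with a fixed positive form. The product $*$ is the sum of $\bigoplus a_i*_i$ and an invariant holomorphic tensor. Proposition \ref{P:key} for the factors (trivial in rank one) and Lemma \ref{L:est} give $|\vartheta(u*u)|\le C\|u\|^2$. Also $|\vartheta(u)|\le C\|u\|$.

Write $v=u-\lambda z$, with the $V_0$ component of $u$ in a fixed complement of $\C p$. Then $h(u,u)\ge\|u\|^2/C$ and $|\lambda|=|\vartheta(u)/\vartheta(z)|\le C\|u\|$. Hence
\[
h(v*v,z)=(1-\kappa)\vartheta(u*u)-\lambda^2F=O(1-\kappa)\|u\|^2,
\]
while $h(v,v)=h(u,u)-|\lambda|^2F\ge\|u\|^2/2C$ for $\kappa$ near $1$.
\end{proof}

\subsection{Curvature bounds}

\begin{theorem}\label{T:cat0}
For $0\le\kappa<1$, the cone $X^\kappa$ is CAT(0).
\end{theorem}

\begin{proof}
In rank one it is the cone over a line. By induction and Lemma \ref{L:chart}, $X^\kappa$ is locally a product of CAT(0) cones away from its vertex. Here we use that local fundamental groups inject, as one sees by forgetting the other mirrors. So $L^\kappa$ is locally CAT(1), uniformly by cocompactness. We must show that it is CAT(1).

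Differentiating $\nabla h=0$ in $\kappa$ gives $\nabla_v\Sigma=-(v*)-(v*)^\dagger$ for a real tangent vector $v$. Hence $\nabla_v(\Sigma z)=(1-\kappa)\Sigma v-v-(v*)^\dagger z$. For the time-dependent vector field
\[
\xi=-\frac{\Sigma z}{2(1-\kappa)}-\frac z{(1-\kappa)^2}
\]
we get
\begin{equation}\label{E:flow}
\dot h(v,v)+2\re h(\nabla_v\xi,v)=\frac{\re h(v*v,z)-h(v,v)}{1-\kappa}.
\end{equation}
By \eqref{E:F}, the radius $\sqrt F/(1-\kappa)$ is constant along trajectories of $\xi$. By Lemma \ref{L:est}, the derivative of $\log|\Delta|$ along them is $O(1+|\log|\Delta||)$, locally uniformly in $\kappa\in[0,1)$. So trajectories never reach a mirror, and the flow identifies the regular parts of all the links.

Under this identification, \eqref{E:flow} is the derivative of the metric. Proposition \ref{P:key} therefore shows that the distance functions of the links satisfy
\begin{equation}\label{E:mono}
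d_{\kappa'}\le d_\kappa\le\frac{1-\kappa}{1-\kappa'}\,d_{\kappa'}\qquad(\kappa<\kappa').
\end{equation}
In particular the identification extends to the completions. A vector tangent to the link has the form $v=itz+v'$, with $t$ real and $h(v',z)=0$. For it, $h(v*v,z)=-t^2F+h(v'*v',z)$. So by Lemma \ref{L:end} and \eqref{E:flow}, all lengths tend to $0$ at a uniform rate as $\kappa\to1$.

Now let $\gamma$ be a loop of length $\ell<2\pi$ in $L^\kappa$. After a small homotopy we may assume it is smooth and lies in the regular part, where it has a smooth null-homotopy. So $\gamma$ is shrinkable for $\kappa'$ close to $1$. Suppose it is shrinkable for some $\kappa'>\kappa$. By Lemma \ref{L:bow}(2) and \eqref{E:mono}, it contracts through loops of $d_{\kappa'}$-length at most $\ell$. It is then shrinkable for every $\kappa''<\kappa'$ with $(1-\kappa'')/(1-\kappa')<2\pi/\ell$. Finitely many such steps reach $\kappa$, and Lemma \ref{L:bow}(1) applies.
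\end{proof}

For $\kappa$ slightly greater than $1$, Lemma \ref{L:end} shows that $h$ is Lorentzian and $z$ is negative. This defines a complex hyperbolic metric on $\bP(V^\circ)$, as in \cite{CHL}.

\begin{proposition}\label{P:proj}
The completed universal cover of $\bP(V^\circ)$ in this metric is CAT($-1$).
\end{proposition}

\begin{proof}
The space is complete and simply connected, so we may work locally. By Lemma \ref{L:chart}, the branched cover of $V$ is locally a neighborhood of $(1,0)$ in $\C\times X$. Here $\C$ is negative definite, and $X$ is a product of a Euclidean space and cones from Theorem \ref{T:cat0}. Up to reparametrization, scalars act diagonally. Put
\[
\langle x,y\rangle=\tfrac12\bigl(|x|^2+|y|^2-d(x,y)^2\bigr),\qquad\beta\bigl((u,x),(v,y)\bigr)=\re(u\bar v)-\langle x,y\rangle .
\]
Since $X$ is a CAT(0) cone, $\beta$ is convex and positively homogeneous in each variable. Our space is locally the quotient of $\{\beta(b,b)=1\}$ by the rotations $e^{i\theta}$. Near $(1,0)$ define
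\[
\cosh D(b,b')=\max_{|\theta|\le\pi/2}\beta(b,e^{i\theta}b').
\]
The maximum occurs at small $\theta$, so $D$ descends to the quotient and is symmetric. We have $D(b,b)=0$, because $\langle x,e^{i\theta}x\rangle\ge|x|^2\cos\theta$. Taking representatives with $u,v>0$ shows that $D$ is positive on distinct orbits.

Choose representatives with $\beta(b,b')=\cosh\ell$, where $\ell=D(b,b')$. In the flat sector they span, set
\[
\gamma(t)=\frac{\sinh(\ell-t)\,b+\sinh(t)\,b'}{\sinh\ell}.
\]
Convexity of $\beta$, followed by maximizing over $\theta$, gives for every $e$
\begin{equation}\label{E:comp}
\sinh\ell\,\cosh D(\gamma(t),e)\le\sinh(\ell-t)\cosh D(b,e)+\sinh t\,\cosh D(b',e).
\end{equation}
If we could choose $t>D(b,e)$ with $\ell-t>D(b',e)$, the right side would be less than $\sinh\ell$. So $D$ satisfies the triangle inequality. We have $\beta(\gamma(s),\gamma(t))=\cosh(s-t)$, and the same convexity gives $D(\gamma(s),\gamma(t))\le|s-t|$. So $\gamma$ is a geodesic, and \eqref{E:comp} is the CAT($-1$) inequality.

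It remains to compare $D$ with the completed Riemannian distance $d$. They agree locally on the regular part, so $D\le d$. The quantity $2\beta-2$ is the squared Lorentzian interval, so near any $b$ it can be computed in a chart centered at $b$. There $D(b,\cdot)$ is the length of a radial segment. Hence $D$-geodesics have the same length for $d$, and $D=d$ locally.
\end{proof}

\section{The model spaces}\label{S:model}

From here through Section \ref{S:final} we assume (R), (E) and (D). A \emph{model} is a triple $(M,\cH,\Gamma)$ of one of three kinds:
\begin{enumerate}
\item \emph{hyperbolic}: the triple of Theorem \ref{T:main};
\item \emph{projective}: $\bP(V)$ as above, with its mirrors and their finite group of unitary symmetries;
\item \emph{Euclidean}: a cusp factor, with the crystallographic group of all holomorphic isometries preserving its arrangement.
\end{enumerate}
All three satisfy (R). Let $G$ be the orbifold fundamental group of $\Gamma\backslash(M-\cH)$. Let $Y$ be the universal branched cover of $M$ along $\cH$, with one point added for each lifted cusp. Then $G\backslash Y$ is compact. We use $Y$ as a name for the model, and write $G(Y)$ when needed.

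\subsection{Metrics}

\begin{proposition}\label{P:metric}
Every $Y$ has a complete $G$-invariant CAT($-1$) metric inducing its topology.
\end{proposition}

\begin{proof}
The projective case is Proposition \ref{P:proj}.

\head{The hyperbolic case.} Choose an invariant family of disjoint horoballs, each meeting only the hyperplanes through its cusp. Let $b$ denote depth in them, which is a concave function. Let $f\ge0$ be smooth, vanish on $(-\infty,0]$, and satisfy $f'\ge0$ and $f''\le\frac12$. Multiply the metric of $B$ by $e^{-2f(b)}$. The formula for a conformal change bounds the sectional curvature by $-\frac12$, and the hyperplanes remain totally geodesic.

For bounded $f$ this metric is complete. By \cite[Theorem 1.2]{A1}, a cover of a complete manifold, branched along a locally finite totally geodesic arrangement of codimension two, inherits an upper curvature bound locally if its tangent cones are CAT(0). So Theorem \ref{T:cat0} with $\kappa=0$ and the Cartan--Hadamard theorem make the branched cover CAT($-\frac12$).

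Now let bounded functions $f$ increase to one of linear growth. Distances converge, so the completion of the limit is CAT($-\frac12$). The deep part of each lifted horoball has arbitrarily small diameter, so this completion is $Y$. Finally rescale.

\head{The Euclidean case.} In dimension one, declare the points of $\cH$ to be orbifold points of order two, and lift the uniformizing hyperbolic metric.

In higher dimension, let $W'$ be generated by the reflections of order at least $3$ in $\Gamma$ with mirrors in $\cH$. It is normal in $\Gamma$. It contains its commutators with translations, so it is crystallographic. By the Shephard--Todd classification, its linear part is $G_4$, $G_5$, $G_8$, $G_{25}$ or $G_{32}$. Each of these is the linear part of just one crystallographic reflection group \cite{Po}. The five groups of Theorem \ref{T:para} realize them in this order. Indeed they contain them as the local groups of types $A_2,B_2,A_2,A_3,A_4$, and the first is generated by one conjugacy class.

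Next, $\cH$ contains the mirror of every reflection of order at least $3$ in $W'$. Every orbit of mirrors of the linear part must be represented in $\cH$, since the reflections generate. So consider two reflections in $W'$ with the same linear part $s$. They differ by a translation $t$ along the root line of $s$. In each of the five groups, some other reflection $s'$ satisfies $ss's=s'ss'$, and $(1-s)(1-s')$ acts on that line as $-s$. Hence $t=(1-s)t'$ for a translation $t'\in W'$, and the two reflections are conjugate. The same reasoning applies to the arrangement in Theorem \ref{T:para}, so it equals $\cH$. Proposition \ref{P:proj} now gives a CAT($-1$) metric on $Y$, coming from a $W'$-invariant complex hyperbolic metric on $M-\cH$. Choose $\kappa$ so that the holonomy is irreducible.

It remains to check invariance under $\sigma\in\Gamma$. Near a generic point of a mirror, the developing map is $(u^\lambda,z')$ in equivariant coordinates $(u,z')$, with the same $\lambda$ for all mirrors. So the underlying projective connection and its image under $\sigma$ have the same polar parts. Their difference extends to a holomorphic tensor of type $(1,2)$ on $M$. It is $W'$-invariant, hence constant. It is then zero, because each of the five linear parts contains a nontrivial scalar. So $\sigma$ preserves the projective structure, which determines the metric by irreducibility.
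\end{proof}

\subsection{Flats and normal models}
Cusp points count as strata of $Y$. A \emph{flat} is the closure $S$ of a stratum $S^\circ$. Near a point $p\in S^\circ$ that is not a cusp, $Y$ is homeomorphic to $V_0\times X_1\times\dots\times X_k$, with one cone for each irreducible component of the local reflection group. The $k$ flats defined locally by the vertices of the $X_j$ are the \emph{factors} of $S$, or the factors \emph{at} $p$. A flat with exactly one factor is \emph{irreducible}.

For such a flat $w$, with normal space $V_w$, put $N_w=\pi_1(V_w^\circ)\subset G$. The \emph{twist} $\tau_w\in N_w$ is the class of the Hopf circle. If $\dim V_w\ge2$, then $w$ has one \emph{normal model}, the projective model of $V_w$. Otherwise it has none.

We regard a cusp $c$ as an irreducible flat and as its own only factor. Its normal models are its cusp factors, its twist generates the vertical translations, and $N_c$ is the subgroup of its stabilizer preserving each cusp factor.

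Write $Y_{w,i}$ for the normal models of $w$, and $Y_w$ for their product. Transversally to $w^\circ$, the space $Y$ is the cone on a principal $\R$-bundle over $Y_w$. The group $N_w/\langle\tau_w\rangle$ has finite index in $\prod G(Y_{w,i})$. The product $N_p$ of the $N_w$, over the factors at $p$, has finite index in the stabilizer of $p$.

\begin{lemma}\label{L:flats}
The fixed set of $\tau_w$ is $w$. Flats are convex, have one branch at each of their points, and are closed under nonempty intersection.
\end{lemma}

\begin{proof}
We induct on dimension. At any $p\in w$, the element $\tau_w$ is the twist of a local branch of $w$. By the local description and induction, its fixed set near $p$ is exactly that branch. So $w$ is open and closed in the fixed set, which is convex. An intersection of irreducible flats is therefore convex. Near each point it is one branch of a flat, again by induction, so it is a flat. In particular each flat is the intersection of its factors.
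\end{proof}

Thus a flat $S\supsetneq w$ corresponds to a product $S/w$ of flats of the $Y_{w,i}$. An irreducible $v\supsetneq w$ corresponds to an irreducible flat of a single $Y_{w,i}$, with the same normal space and twist.

\subsection{Chambers}
Triangulate $G\backslash Y$ compatibly with the strata and the orbifold locus. Lift to $Y$ and subdivide, so that flats are full subcomplexes. Let $Z=Z(Y)$ be the set of top-dimensional simplices, called \emph{chambers}, with the metric of the dual graph. We identify a chamber with its barycenter. The group $G$ acts freely and geometrically on $Z$.

Let $Z_p$ be the set of chambers containing $p$. It is connected, and $N_p$ has finitely many orbits on it. For $T\subset Y$ put $Z(T)=\bigcup_{p\in T}Z_p$. For irreducible $w$, let $P_w$ be the union of the $Z_p$ such that $w$ is a factor at $p$.

Barycentric coordinates are uniformly continuous, by cocompactness. So we can fix $\epsilon>0$ with the following properties.
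\begin{enumerate}
\item[(F1)] Every ball of radius $3\epsilon$ lies in the open star of a vertex. Each flat meeting the ball then contains that vertex. Barycenters of chambers are more than $\epsilon$ from all proper flats.
\item[(F2)] For each $\eta>0$ there is $\delta>0$ such that, if $y$ is at least $\eta$ from a flat $C$, the $\delta$-ball about $y$ lies in the open star of a vertex outside $C$.
\end{enumerate}

From now on all bounds are uniform, meaning that they depend only on the model, and $\approx$ means equality up to bounded error. A family with finitely many orbits is \emph{cofinite}. We often use that two equivariant maps from a cofinite set to a metric space are a bounded distance apart. Since $G$ acts freely on $Z$, coarsely natural maps out of $Z$ can be made exactly equivariant. We make all choices once for each isomorphism class of model.

Linear projection maps $M-\cH$ to the arrangement complement of each normal model of $w$. Lifting it gives a map
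\[
\varphi_w:Z\to Z(Y_w):=\textstyle\prod_iZ(Y_{w,i}),
\]
equivariant for the stabilizer of $w$.

\section{Nesting and orthogonality}\label{S:index}

The index set $\fS(Y)$ contains three kinds of domain:
\begin{enumerate}
\item each flat $S$ of $Y$, including those of dimension zero;
\item an \emph{angle domain} $A_w$ for each irreducible flat $w$;
\item each flat of each normal model $Y_{w,i}$.
\end{enumerate}
The \emph{support} $C_U$ of a domain $U$ is $S$ in the first case and $w$ in the others. Domains of the last two kinds are called \emph{normal}. There is a natural inclusion of $\fS(Y_w):=\bigsqcup_i\fS(Y_{w,i})$ into $\fS(Y)$.

Let $\fN_S$ be the set of normal domains whose support contains $S$, and put $\fN_p=\fN_S$ for $p\in S^\circ$. This set is the disjoint union of the \emph{blocks} $\{A_w\}$ and $\fS(Y_{w,i})$, where $w$ runs over the factors of $S$. We define the relations by induction on dimension.
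\begin{enumerate}
\item In $\fN_S$, different blocks are orthogonal, and each block keeps its own relations.
\item A flat $S$ is orthogonal to exactly the members of $\fN_S$. A domain is nested in $S$ when it is orthogonal to every member of $\fN_S$.
\end{enumerate}
There are no other relations. If $S'\subset S$, then $\fN_S$ meets each block of $\fN_{S'}$ in all of it, none of it, or a set $\fN_T$ of a normal model. So by induction (1) does not depend on $S$. Flats are nested exactly by inclusion. If $U\sqsubseteq V$ and $V$ is normal, then $U$ is normal and $C_U\supset C_V$.

\begin{lemma}\label{L:orth}
\begin{enumerate}
\item If $U\perp V$ are normal, the twist of $C_U$ preserves $C_V$.
\item If $\cO$ is a finite orthogonal set of normal domains, then $S=\bigcap_{U\in\cO}C_U$ is nonempty. Every domain orthogonal to $\cO$ is nested in $S$ or belongs to $\fN_S$.
\end{enumerate}
\end{lemma}

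\begin{proof}
(1) Work at a common point of the supports. The claim is clear from the local description, unless $U$ and $V$ are both normal domains of the same normal model. There it holds by induction.

(2) The twist of one support preserves the intersection of the others, which we may assume nonempty. It therefore fixes the projection of its own fixed set to that intersection. So $S\ne\emptyset$.

A flat orthogonal to $\cO$ lies in $S$. Let $T$ be normal and orthogonal to $\cO$, so that $S\cap C_T\ne\emptyset$. Then $T$ lies in a block belonging to a factor $w$ of $S\cap C_T$. If $w\supset S$, then $T\in\fN_S$. Otherwise either $T=A_w$, which is orthogonal to $\fN_S$, or $T\in\fS(Y_{w,i})$. In the last case the members of $\cO$ in that block are normal domains of $Y_{w,i}$, and their supports there meet in the $i$th component of $S/w$. Induction finishes the proof.
\end{proof}

\begin{proposition}\label{P:index}
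\textup{(H0)} holds, and nested pairs form a cofinite family.
\end{proposition}

\begin{proof}
The properties of the two relations follow from the definitions by induction, with greatest element $Y$. By Lemma \ref{L:orth}, a finite orthogonal set lies in some $\fN_S\cup\{S\}$. So orthogonal sets are cofinite, by induction. A pair $U\sqsubseteq S$ is determined by $U$ and the maximal elements of $\fN_S$, which together form an orthogonal set. The other nested pairs lie in a block. So nested pairs are cofinite.

We claim that, for any orthogonal set $\cO$, the maximal domains orthogonal to $\cO$ are pairwise orthogonal. If $\cO$ contains a flat $S$, this follows by induction in the blocks of $\fN_S$. Otherwise Lemma \ref{L:orth}(2) shows that these domains are $S$ and the corresponding maximal domains of $\fN_S$, and induction applies again.

The last part of (H0), for $V\sqsubsetneq S$, is this claim applied to $V$ together with the maximal elements of $\fN_S$. For a normal ambient domain it holds by induction.
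\end{proof}

\section{Gluing quasi-cocycles}\label{S:glue}

A \emph{quasi-cocycle} on a set $\Omega$ is an antisymmetric function $q:\Omega^2\to\R$ with $q(x,y)+q(y,z)\approx q(x,z)$. If its values are coarsely dense, joining points with suitably bounded $|q|$ turns $\Omega$ into a quasi-line. A family of quasi-cocycles that is invariant up to bounded error can be made invariant, by taking the mean of the supremum and infimum of its translates.

\begin{lemma}\label{L:glue}
Let $C$ be a flat, and $\mathcal F$ a family of flats in $C$ closed under nonempty intersection. Call the members of $\mathcal F$ and the closed simplices of $C$ \emph{patches}. Let $\Omega\to C$ be a surjection of sets, and write $\Omega_P$ for the preimage of $P$. Suppose each patch $P$ has a uniform quasi-cocycle $q_P$ on $\Omega_P$, and that $q_P\approx q_{P'}$ on $\Omega_{P\cap P'}$. Then there is a quasi-cocycle $q$ on $\Omega$, invariant under the symmetries of these data, with $q\approx q_P$ on each $\Omega_P$.
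\end{lemma}

\begin{proof}
Form a graph on $\Omega$ with an oriented edge of weight $q_P(x,y)$ for each $P$ and $x,y\in\Omega_P$. It is quasi-isometric to $C$ electrified along $\mathcal F$, so it is hyperbolic.

\head{Step 1: closed paths with $m$ edges have weight bounded in terms of $m$.} We induct on $m$, the case $m\le2$ being clear. Moving a corner within the intersection of its two patches changes the weight by a bounded amount. If two nonconsecutive patches meet, cut the path there into two shorter closed paths.

Otherwise move the corners so that the geodesic polygon they span in $C$ has nearly minimal perimeter. Suppose one side is very long. By (G4), a point $y$ of it far from all corners is within $\epsilon$ of another side. Both sides are long, so their patches are flats, and by (F1) these share a vertex near $y$. The patches are then consecutive. Moving their common corner to that vertex greatly shortens the polygon, a contradiction.

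So the perimeter is bounded. By (F1) we may replace each side by a bounded edge path in its patch. Coning off by geodesics and applying (F1) again fills the resulting loop with boundedly many simplicial triangles. Each contributes bounded weight.

\head{Step 2: the construction of $q$.} By the linear isoperimetric inequality, there is $\Lambda>0$ such that every closed path $\gamma$ has weight at most $\Lambda|\gamma|$. Following an idea of Neumann and Reeves \cite{NR}, put
\[
\mu(x,y)=\sup_\gamma\bigl(\operatorname{weight}(\gamma)-2\Lambda|\gamma|\bigr),\qquad q(x,y)=\tfrac12\bigl(\mu(x,y)-\mu(y,x)\bigr),
\]
where $\gamma$ runs over paths from $x$ to $y$. Comparison with a geodesic shows that $\mu$ is finite and that nearly optimal paths are uniform quasi-geodesics. So $\mu(x,y)\approx\mu(x,o)+\mu(o,y)$ whenever $o$ is near a geodesic from $x$ to $y$. Taking $o$ to be a center of a triangle shows that $q$ is a quasi-cocycle. Comparison with a single edge gives $q\approx q_P$.
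\end{proof}

\begin{corollary}\label{C:qm}
For each irreducible flat $w$ there is a homogeneous quasimorphism $\phi_w:N_w\to\R$ with $\phi_w(\tau_w)>0$. It vanishes on $N_p$ for every $p\notin w$ near $w^\circ$. It depends only on the normal data of $w$, and is invariant under their symmetries.
\end{corollary}

\begin{proof}
If $w$ has no normal model, then $N_w=\Z$. Otherwise each normal model $Y'$ carries a principal $\R$-bundle $\Omega$: the link $L^0$ in the projective case, and the pulled-back Heisenberg bundle in the Euclidean case. A central extension $\widetilde G$ of $G(Y')$ by $\R$ acts on $\Omega$.

The stabilizer of a simplex acts over it by constant translations, since the local group of the simplex fixes these fibers. So we can choose sections over the closed simplices, equivariantly up to constants. Differences of fiber coordinates give cocycles $q_P$. Apply Lemma \ref{L:glue} with $\mathcal F$ empty, and set $\phi(g)=\lim q(x,g^kx)/k$. This quasimorphism of $\widetilde G$ is the identity on $\R$, and vanishes on elements that fix a point of $\Omega$.

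If $w$ is not a cusp, restrict $\phi$ to $N_w$. At a cusp, the lifted horosphere is the sum of the bundles of the cusp factors, and we add their quasimorphisms.
\end{proof}

If $w$ is a factor at $p$, choose an $N_p$-equivariant map $z\mapsto g_z$ from $Z_p$ to $N_w$. Put $q^p_w(z,z')=\phi_w(g_z^{-1}g_{z'})$. Up to bounded error this does not depend on the choice.

\section{Projections and statement of the goal}\label{S:proj}

For a flat $S$, let $\cC S$ be $S$ electrified along its proper subflats, and let $\pi_S$ be nearest-point projection. Applied to the normal models, this defines $\cC U$ for every $U$ other than an angle domain. The projection to $A_w$ will be given by a quasi-cocycle $q_w$ on $Z$, with $\cC A_w$ the associated quasi-line. Two projections \emph{agree} if they are uniformly close; for angle domains this refers to the quasi-cocycles.

\begin{theorem}\label{T:goal}
For every model, $Z$ has a hierarchy of this form, with index set $\fS(Y)$ and a cofinite family of pairs $(U,z\in\cA_U)$, such that:
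\begin{enumerate}
\item[(I1)] $\pi_U(Z_p)$ is bounded whenever $p\notin C_U$;
\item[(I2)] for $U\in\fS(Y_w)$, the map $\pi_U$ agrees on $P_w$ with $\varphi_w$ followed by the projection of $Z(Y_w)$ to $U$;
\item[(I3)] if $w$ is a factor at $p$, then $q_w$ agrees with $q^p_w$ on $Z_p$.
\end{enumerate}
\end{theorem}

The proof is by induction on dimension. We assume the theorem, and the lemmas below, for all normal models of $Y$.

\subsection{Local hierarchies}
Fix $z_0\in Z_p$. The functions $q^p_w(z_0,\cdot)$ and $\varphi_w$ give a quasi-isometry
\begin{equation}\label{E:local}
Z_p\to\prod_{w\text{ a factor at }p}\bigl(\R\times Z(Y_w)\bigr),
\end{equation}
because $\phi_w$ is a quasimorphism that is nonzero on the central subgroup $\langle\tau_w\rangle$. So $Z_p$ carries a product of hierarchies, indexed by $\fN_p$ and satisfying (H1)--(H5). Call its projections $\pi^p_U$ and its active regions $\cA^p_U$.

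\begin{lemma}\label{L:compat}
\begin{enumerate}
\item If $u\subsetneq w$ are irreducible and $U\in\fS(Y_w)$, the projections to $U$ through $\varphi_u$ and through $\varphi_w$ agree on $P_u\cap P_w$.
\item Let $p$ lie in the smallest closed simplex containing $p'$. On $Z_{p'}$, the map $\pi^p_U$ agrees with $\pi^{p'}_U$ if $U\in\fN_{p'}$, and is bounded if $U\in\fN_p-\fN_{p'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The common stabilizer of $u$ and $w$ is cofinite on $P_u\cap P_w$. So after a bounded equivariant change, $\varphi_u$ maps this set into $P_{w/u}$, and $\varphi_{w/u}\varphi_u\approx\varphi_w$ on it. Now use (I2) in $Y_u$.

(2) Let $U$ belong to a block of the factor $w$ at $p$. If $p'\in w$, the two definitions coincide. Otherwise let $S$ be the flat with $p'\in S^\circ$. It determines a product of flats in $Y_w$; take a generic point $\bar p$ of this product. The group $N_{p'}$ acts on $Y_w$ through $N_{\bar p}$, so $\varphi_w(Z_{p'})$ lies near $Z_{\bar p}$. For $U\in\fS(Y_w)$ the claim now follows from (I1)--(I3) in $Y_w$, as in (1). For $U=A_w$ it follows from the vanishing in Corollary \ref{C:qm}.
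\end{proof}

By (2), for a normal domain $U$ that is not an angle domain, the maps $\pi^p_U$ fit together to a map on $Z(C_U)$. Angle domains need more.

\subsection{Angle domains}
For any $p\in w$, write $q^p$ for the quasi-cocycle of $A_w$ in the local hierarchy at $p$. For irreducible $v\subsetneq w$, write $\bar q^{\,v}$ for the quasi-cocycle of $A_w$ in $Y_v$, pulled back to $P_v$.

\begin{proposition}\label{P:angle}
There is an invariant quasi-cocycle $q_w$ on $Z(w)$ that agrees with every $q^p$ and every $\bar q^{\,v}$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{L:glue} with $C=w$ and $\Omega=\{(p,z):p\in w,\ z\in Z_p\}$. Let $\mathcal F$ consist of the irreducible flats properly contained in $w$. If two of these meet, both contain the unique factor of their intersection that lies in $w$. So the intersection is irreducible.

For a closed simplex $t$, choose a chamber $z_1\supset t$ and put
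\[
q_t\bigl((p,z),(p',z')\bigr)=q^p(z,z_1)+q^{p'}(z_1,z').
\]
By Lemma \ref{L:compat}(2), this is coarsely independent of $z_1$ and compatible with faces. For $v\in\mathcal F$, choose $z_1\in Z_p\cap P_v$ and $z_1'\in Z_{p'}\cap P_v$, and put
\[
q_v\bigl((p,z),(p',z')\bigr)=q^p(z,z_1)+\bar q^{\,v}(z_1,z_1')+q^{p'}(z_1',z').
\]
This is coarsely independent of the choices. Indeed $q^p$ is the restriction of $\bar q^{\,u}$, where $u\subset v$ is a factor at $p$, so Lemma \ref{L:compat}(1) applies.

For $t\subset v$, taking $z_1=z_1'\supset t$ shows that $q_t\approx q_v$. For $u\subsetneq v$ in $\mathcal F$, take $z_1,z_1'\in P_u\cap P_v$; then Lemma \ref{L:compat}(1) shows that $q_u\approx q_v$ over $u$. So Lemma \ref{L:glue} applies. Its output descends coarsely to $Z(w)$, since a chamber meets $w$ in a single face.
\end{proof}

\subsection{Extending the projections}
Each normal $U$ now has a projection $\pi_U^0$ on $Z(C_U)$ satisfying (I2) and (I3). Let $r$ be nearest-point projection to the closed $\epsilon$-neighborhood of $C_U$. By (F1), $Z_{r(y)}\subset Z(C_U)$. For $y\notin C_U$ put $\psi(y)=\pi^0_U(Z_{r(y)})$. Define $\pi_U(z)$ by choosing a point of $\psi(z)$ equivariantly.

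\begin{lemma}\label{L:bgi}
The map $\pi_U$ agrees with $\pi^0_U$ on $Z(C_U)$, satisfies \textup{(I1)}, and is coarsely Lipschitz. For every domain $U$, if $[y,y']$ stays at least $\eta>0$ from $C_U$, then $\pi_U(Z_y\cup Z_{y'})$ has diameter bounded in terms of $\eta$.
\end{lemma}

\begin{proof}
For flats the last claim is (G1). Let $U$ be normal, and let $y,y'$ be at least $\eta$ from $C_U$ and close enough in terms of $\eta$. By (F1) and (F2), the points $r(y),r(y')$ lie in the open stars of a vertex $v\in C_U$ and a vertex $v'\notin C_U$. Lemma \ref{L:compat}(2), applied to the edge $[v,v']$, shows that $\psi(y)\cup\psi(y')$ is bounded.

So $\psi$ varies boundedly along paths that have a fixed modulus of continuity and keep a fixed distance from $C_U$. Apply this to straight segments in a chamber $z$. It gives $\pi_U(z)\approx\psi(y)$ for $y\in z$ at least $\eta$ from $C_U$, with error depending on $\eta$. If $z$ meets $C_U$, take $y\in z$ at distance $\epsilon$ from $C_U$ to get agreement with $\pi^0_U$. Taking $y$ to be a vertex gives (I1). The Lipschitz property follows, since adjacent chambers share a regular point.

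For the last claim, project $[y,y']$ to the $\eta'$-neighborhood of $C_U$, where $\eta'=\frac12\min(\eta,\epsilon)$. By (G1) the result has bounded length. Its endpoints are joined to $r(y)$ and $r(y')$ by radial segments of length at most $\epsilon$.
\end{proof}

\begin{lemma}[Gates]\label{L:gate}
For all $x\in Z$ and $p\in Y$ there is $z\in Z_p$ with $\pi_U(z)\approx\pi_U(x)$ for all $U\in\fN_p$.
\end{lemma}

\begin{proof}
By \eqref{E:local}, (I2) and (I3), it suffices to find, for each factor $w$ at $p$, a chamber of $P_w$ with the same coordinates as $x$ in $\fS(Y_w)$. We may assume this is known for irreducible flats properly containing $w$.

Let $y$ be the point at distance $\epsilon$ from $w$ on the shortest path from $x$ to $w$. There are vertices $v\in w$ and $v'\notin w$ whose open stars both contain a ball of uniform radius $\delta$ about $y$. Let $S$ be the smallest flat containing $w$ and $v'$. Its factors properly contain $w$. So the lemma holds at a point of $S^\circ$ in the open star of $[v,v']$. This gives $z\in Z_v\cap Z_{v'}$ with the same coordinates as $x$ in $\fN_S$.

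If $U\in\fS(Y_w)-\fN_S$, then $v'\notin C_U$, so $d(y,C_U)\ge\delta$. Since $C_U\supset w$, convexity shows that all of $[x,y]$ is at least $\delta$ from $C_U$. Lemma \ref{L:bgi} gives $\pi_U(x)\approx\pi_U(Z_{v'})\approx\pi_U(z)$. So $z$ has the required coordinates.

If $w$ is a factor at $v$, then $z\in P_w$. Otherwise some factor $u$ at $v$ is properly contained in $w$. Apply the lemma in $Y_u$ to move $\varphi_u(z)$ into $P_{w/u}$, and lift the result to $z'\in Z_v$ using \eqref{E:local}. The pairs $(w,z')$ obtained in this way form a cofinite family, so $z'$ is near $P_w$.
\end{proof}

\section{Active regions}\label{S:active}

Choose nonempty sets $\cA_U$ so that the pairs $(U,z\in\cA_U)$ form an invariant cofinite family. Any two choices are uniformly Hausdorff close. By enlarging, we may assume that $\cA_S\supset Z(S^\circ)$ for flats, that $\cA_U\supset\cA^p_U$ for normal $U$ and $p\in C_U$, and that nested domains have intersecting active regions. Conversely, $\cA_S$ lies near $Z(S^\circ)$, and $\cA_U$ lies near $\bigcup_p\cA^p_U$. Cofiniteness also shows that $\cA^{p'}_U$ lies near $\cA^p_U$ when $p,p'\in C_U$ are as in Lemma \ref{L:compat}(2).

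\subsection{Density}
An orthogonal set lies in some $\fN_S\cup\{S\}$. Local density at $p\in S^\circ$ realizes any coordinates in its normal members, while $\pi_S(Z_p)\approx p$ is arbitrary. This proves (H1).

\subsection{Bounded projections}

\begin{proposition}\label{P:bounded}
\textup{(H2)} holds.
\end{proposition}

\begin{proof}
Suppose $U\pitchfork V$ or $U\sqsubsetneq V$.

\head{Case 1: $V$ is a flat $S$.} Then $C_U\not\supset S$. By (G1), either $p_S(C_U)$ is bounded, or each of its points is near a point of $C_U$ within $\epsilon$ of $S$. In the latter case (F1) puts it near the proper subflat $C_U\cap S$, which is electrified. So $\pi_S(Z(C_U))$ is bounded.

\head{Case 2: both are normal.} Disjoint supports are at least $\epsilon$ apart, and then Lemma \ref{L:bgi} bounds $\pi_V(Z(C_U))$. Otherwise put $w=C_U\cap C_V$. Since $U,V$ lie in one block of $\fN_w$, the flat $w$ is irreducible and $U,V\in\fS(Y_w)$.

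By (I2) and (H2) in $Y_w$, the sets $\pi_V(\cA^p_U)$ with $p\in w^\circ$ all lie near one point $\rho$. For any $p\in w$, the set $\pi_V(\cA^p_U)$ is bounded by the local hierarchy. Comparison with a nearby $p'\in w^\circ$ puts it near $\rho$.

For $p\in C_U-C_V$, start at a vertex of its simplex outside $C_V$. Travel along a geodesic in $C_U$ toward $w$, stopping at the first point $y$ at distance $\epsilon$ from $C_V$. By Lemma \ref{L:bgi}, $\pi_V(Z_p\cup Z_y)$ is bounded. By (F1), $y$ lies in the open star of a vertex $v\in w$. The set $\cA^y_U\subset Z_y$ lies near $\cA^v_U$, so $\pi_V(Z_p)\approx\rho$.

\head{Case 3: $U$ is a flat $S$ and $V$ is normal.} Then $V\notin\fN_S$, and some $T\in\fN_S$ is not orthogonal to $V$. Also $V\not\sqsubseteq T$, since otherwise $V\in\fN_S$. So $\pi_V(\cA_T)$ is bounded by Case 2. For $p\in S^\circ$, the set $Z_p$ meets $\cA_T$, and $\pi_V(Z_p)$ is bounded by (I1).
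\end{proof}

\subsection{Structured redundancy}

\begin{proposition}\label{P:red}
\textup{(H3)} holds.
\end{proposition}

\begin{proof}
If $U,V$ are normal and their supports share a point $p$, Lemma \ref{L:gate} reduces both statements to the local hierarchy at $p$.

Suppose they are normal with disjoint supports. Travel along a geodesic from $x$ toward $C_U$ until first coming within $\epsilon$ of either support. After renaming, say it is $C_U$. Continue by a shortest path to $C_U$. Both segments stay $\epsilon$ from $C_V$, by (F1). So $\pi_V(x)\approx\pi_V(\cA_U)$ by Lemma \ref{L:bgi}.

Suppose $V$ is a flat $S$ and $U\pitchfork S$. Let $y=p_S(x)$. If $[x,y]$ comes within $\epsilon$ of $C_U$, then $y$ is within $\epsilon$ of $p_S(C_U)$, so $\pi_S(x)\approx\pi_S(\cA_U)$. Otherwise $\pi_U(x)\approx\pi_U(Z_y)$, and $Z_y$ meets $\cA_S$.

Finally suppose $U\sqsubsetneq S$ and $d_U(x,x')$ is large. By Lemma \ref{L:bgi}, $[x,x']$ comes within $\epsilon$ of $C_U$. By (G2) and (G3), geodesics from $\pi_Sx$ to $\pi_Sx'$ pass near $\pi_S(\cA_U)$.
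\end{proof}

\section{Proof of hierarchical hyperbolicity}\label{S:final}

\subsection{Enough projections}

\begin{proposition}\label{P:enough}
\textup{(H4)} holds.
\end{proposition}

\begin{proof}
Suppose all $d_U(x,x')\le P$, and allow bounds to depend on $P$. We first bound the length of $\gamma=[p_Sx,p_Sx']$, by induction on $\dim S$. By the inductive bound and (G2), each proper subflat of $S$ has bounded projection to $\gamma$. So projection to $\gamma$ is coarsely Lipschitz on $\cC S$, which bounds the length of $\gamma$. Taking $S=Y$ bounds the distance from $x$ to $x'$ in $Y$.

Choose boundedly many points $x=y_0,\dots,y_m=x'$ on $[x,x']$, spaced at most $\epsilon$ apart. Let $v_j$ be a vertex whose open star contains the $2\epsilon$-balls about $y_{j-1}$ and $y_j$. Put $z_0=x$ and $z_m=x'$. For $0<j<m$, let $z_j\in Z_{v_j}\cap Z_{v_{j+1}}$ be the gate of $x$ at the midpoint of $[v_j,v_{j+1}]$.

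We claim that $\pi_U(z_j)\approx\pi_U(x)$ for every normal $U$. If $C_U$ contains both $v_j$ and $v_{j+1}$, this is Lemma \ref{L:gate}. Otherwise $y_j$ is at least $\epsilon$ from $C_U$, and by convexity so is all of $[x,y_j]$ or all of $[y_j,x']$. Lemma \ref{L:bgi} and (I1) then give the claim. Now local (H4) at $v_j$ bounds $d(z_{j-1},z_j)$.
\end{proof}

\subsection{Progress localization}

\begin{proposition}\label{P:progress}
\textup{(H5)} holds.
\end{proposition}

\begin{proof}
If $V$ is normal, all its subdomains lie in $\fN_p$ for any $p\in C_V$. So Lemma \ref{L:gate} reduces us to the local statement.

Let $V=S$ be a flat with $d_S(x,x')\le P$. There is a sequence $v_0,\dots,v_m$ of vertices of $S$, with $m$ bounded in terms of $P$, in which consecutive terms are adjacent or lie in a proper subflat $S_j$. We take $v_0$ and $v_m$ from (F1), applied to the balls about $p_S(x)$ and $p_S(x')$. Let the $U_j$ be the flats $S_j$, together with the smallest flat through each $v_j$ when this is not $S$.

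Let $T\sqsubsetneq S$ be neither nested in nor orthogonal to any $U_j$. If $T$ is normal, then no $v_j$ lies in $C_T$. So in all cases each $\pi_T(Z_{v_j})$ is bounded. Consecutive sets $Z_{v_j}$ either meet each other, or both meet some $\cA_{S_j}$, whose projection is bounded by (H2). Hence $d_T(Z_{v_0},Z_{v_m})$ is bounded in terms of $P$.

It remains to show that $\pi_T(x)\approx\pi_T(Z_{v_0})$, and likewise for $x'$. For a flat $T$ this is (G2). A normal $T$ is orthogonal to $A_w$ for each factor $w$ of $S$, so the twist of $C_T$ preserves $S$ by Lemma \ref{L:orth}. Therefore $p_S(C_T)\subset C_T$. If $[x,p_S(x)]$ came within $\epsilon$ of $C_T$, so would $p_S(x)$, forcing $v_0\in C_T$. So Lemma \ref{L:bgi} applies.
\end{proof}

\subsection{Proofs of the general results}
We have now checked (H0)--(H5) and (I1)--(I3), which proves Theorem \ref{T:goal}.

\begin{proof}[Proof of Theorem \ref{T:main}]
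If (D) holds, apply Theorem \ref{T:goal} and Proposition \ref{P:crit} to the hyperbolic model. The case where (D) fails is in Appendix \ref{A:rel}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:mirrors}(1) and (2)]
Local finiteness follows from discreteness of $\Gamma$. The given reflections fixing a point generate a finite reflection group. Suppose it had a mirror outside $\cH$. The product of the linear forms of the orbit of that mirror would transform by a nontrivial character that is trivial on the generators, which is absurd. So (R) holds. Condition (E) is vacuous in (1). In (2) it holds because a reflection fixing a cusp induces a reflection of the same order on a cusp factor.
\end{proof}

\subsection{The motivating application}
Let $\theta=\sqrt{-3}$. Let $L_k$ be the Eisenstein lattice of rank $k$ whose Gram matrix is tridiagonal, with $3$ on the diagonal and $\theta$ above it. Let $U$ have Gram matrix $\left(\begin{smallmatrix}0&\theta\\\bar\theta&0\end{smallmatrix}\right)$. Vectors of norm $3$ are called roots. After scaling by $2/3$, the real forms of $L_1,L_3,L_4$ are $A_2,E_6,E_8$.

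\begin{proof}[Proof of Theorem \ref{T:cubic} and Corollary \ref{C:mirrors}(3)]
By \cite[Theorems 2.6, 7.1 and 7.2]{ACT}, the moduli orbifold of smooth cubic threefolds is $\Gamma\backslash(B^{10}-\cH)$. Here $\Gamma$ is the projective isometry group of $\Lambda=L_1\oplus L_4^2\oplus U$, and $\cH$ consists of the hyperplanes orthogonal to roots. The monstrous proposal concerns the same construction for $L=L_4^3\oplus U$. In both lattices all inner products are divisible by $\theta$, so each root defines a reflection of order $3$. Thus (R) and (E) hold. Condition (D) at the cusp of a primitive null vector $\rho$ says that the roots of $\rho^\perp/\rho$ have full rank.

For $\rho\in L$, the scaled real form of $\rho^\perp/\rho$ is even and unimodular of rank $24$. By Niemeier's classification, its roots have full rank unless it is the Leech lattice. The Leech lattice does occur \cite{A2}, and has no roots. This proves Corollary \ref{C:mirrors}(3).

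The lattice $\Lambda$ is the orthogonal complement of a copy of $L_3$ in $L$. For $\rho\in\Lambda$, the Niemeier lattice therefore contains $E_6$. The component of its root system containing $E_6$ is preserved by the cube roots of unity, so it has even rank and is $E_6$ or $E_8$. In either case the roots orthogonal to $E_6$ have rank $18$. They lift to roots of $\Lambda$, so (D) holds.
\end{proof}

\appendix
\section{Relative hierarchical hyperbolicity}\label{A:rel}

Suppose $E_0$ has dimension $k>0$ at a cusp $c$. Shrink $N_c$ by a finite index so that it acts on $E_0$ by translations. The translation lattice of the cusp projects discretely to the product of the cusp factors, so it meets $E_0$ in a lattice. Hence $N_c\to\prod G(Y_{c,i})$ still has image of finite index, and its kernel is a lattice in the Heisenberg group $H^{2k+1}$ over $E_0$. This kernel is nilpotent but not virtually abelian. So $\Gh$ is not an HHG, by the Tits alternative \cite[Theorem 4.1]{DHS}. This is the obstruction observed in \cite[Appendix C]{AW}.

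To build the relative structure we change only the domain $A_c$. An element $g\in N_c$ is a product of commuting elements $g_0\in H^{2k+1}$ and $g_i\in\widetilde G(Y_{c,i})$. These are unique up to vertical translations with sum zero. Let $\phi_c(g)$ be $g_0$ translated vertically by $\sum\phi(g_i)$, with $\phi$ as in Corollary \ref{C:qm}. This is well defined, is multiplicative up to bounded central error, and is trivial on the local groups of nearby points.

Define $\cC A_c$ by joining $z,z'\in Z_c$ when $\phi_c(g_z^{-1}g_{z'})$ lies in a fixed large ball, and then adding all translates of these edges under the stabilizer of $c$. This graph is quasi-isometric to $H^{2k+1}$. Now \eqref{E:local} holds with $H^{2k+1}$ in place of $\R$, and Lemma \ref{L:compat} is unchanged. Proposition \ref{P:angle} is not needed for $A_c$, whose support is a point. No other step uses the geometry of $\cC A_c$. As $A_c$ is nest-minimal, Proposition \ref{P:crit} completes the proof of Theorem \ref{T:main}.

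\section{A non-example}

We prove Theorem \ref{T:counter}. The obstruction is modeled on the one found by Wise and Woodhouse for cubulated groups \cite{WW}.

\head{The arrangement.} Let $\cO=\Z[\sqrt{-2}]$, and let $\Gamma$ be the projective isometry group of the standard lattice $\cO^{3,1}$. Let $\cH$ consist of the hyperplanes orthogonal to vectors of norm $1$ or $2$. These are mirrors of reflections of order $2$ in $\Gamma$.

At any cusp, $\rho^\perp/\rho$ is unimodular of rank two. A reduced Gram matrix has diagonal entries $a\le c$ and off-diagonal entry $b$ with $|b|^2\le\frac34a^2$. Then $ac-|b|^2=1$ forces $c\le2$. So (D) holds.

At the standard cusp, the arrangement in $E=\C^2$ consists of the lines
\[
\sqrt{-2}\,z_j\in\cO,\qquad z_1\pm z_2\in\cO .
\]
They all miss $\R^2+i\mathcal T$, where $\mathcal T$ is the triangle $0<y_2<y_1<1/\sqrt2$. Lift this region to a region $\mathcal R$ in the branched cover $\widehat E$, which is CAT(0) by Theorem \ref{T:cat0}. Since $\R^2$ is Lagrangian, the real and vertical translations lift to a subgroup $A\cong\Z^3$ of $\Gh$. It injects into $\Gamma$, and has finite index in the stabilizer of $\mathcal R$.

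\head{The subgroup $A$ is highest.} This means that no finite index subgroup of $A$ lies in a copy of $\Z^4$. Suppose $g$ centralizes such a subgroup. Then $g$ commutes with a power of $\tau_c$, whose only fixed point in $Y$ is $c$. (The hyperbolic case of Proposition \ref{P:metric} does not use (E).) So $g$ acts on $\widehat E$.

Let $\Pi\subset\mathcal R$ lie over a plane $\R^2+iy$. The Euclidean planes $\Pi$ and $g\Pi$ are parallel, so they bound a Euclidean slab. If the slab left $\mathcal R$, its interior would contain a generic point of a lifted line, near which $\widehat E$ is the product of $\C$ and the cone over $\R$. Projecting the slab to that cone would give a Euclidean disk about its vertex, which is impossible. Hence $g$ preserves $\mathcal R$, and $A$ is highest.

\head{Three subgroups of rank two.} The sides of $\mathcal T$ correspond to the lines $z_2=0$, $z_1=z_2$ and $z_1=i/\sqrt2$. Let $\tau_1,\tau_2,\tau_3$ be the twists of their lifts adjacent to $\mathcal R$. Each $\tau_j$ is trivial in $\Gamma$, so $A_j=A\cap\tau_jA\tau_j^{-1}$ is the centralizer of $\tau_j$ in $A$. This consists of the elements of $A$ preserving the $j$th line. So the $A_j$ have rank two, are pairwise incommensurable, and all contain $\tau_c$.

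\head{The contradiction.} Suppose $\Gh$ is an HHG. Highest abelian subgroups of an HHG are hierarchically quasiconvex \cite{AH}. So are intersections of two such subgroups, by the characterization through hierarchy paths \cite[Proposition 5.7]{RST}. A free abelian subgroup of an HHG has unbounded projection to finitely many domains. These are pairwise orthogonal, the projections are quasi-lines, and the hierarchically quasiconvex hull is quasi-isometric to their product \cite[Proposition 2.17]{HRSS}. Hence $A$ has exactly three such domains, and each $A_j$ has exactly two.

After passing to finite index, translation along the three quasi-lines gives nonzero homomorphisms $\chi_1,\chi_2,\chi_3:A\to\R$ with trivial common kernel. Each $A_j$ lies in the kernel of one of them. Different $A_j$ give different homomorphisms, since any two generate a finite index subgroup of $A$. So a power of $\tau_c$ lies in all three kernels, a contradiction.\qed

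\end{document}
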